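\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Toro}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Horseshoes and the Generic Entropy Conjecture]
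{Horseshoes and the Entropy Conjecture\\ for Generic Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification}. Primary 37C20; Secondary 37B40, 37D25}
\thanks{{\em Key words and phrases}. topological entropy, homological entropy, horseshoe, generic diffeomorphism, Lyapunov exponents}

\begin{abstract}
We prove that, on every closed manifold and for every $1\le r\le\infty$, the topological entropy of a $C^r$-generic diffeomorphism is the supremum of the entropies of its horseshoes. In fact every ergodic measure of positive entropy, hyperbolic or not, is approximated by horseshoes. The same holds for generic symplectomorphisms. As a consequence, Shub's entropy conjecture is true for $C^r$-generic diffeomorphisms. We also prove it for $C^r$-generic self-maps.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a self-map of a closed manifold $M$. We write $h_{top}(f)$ for its topological entropy and $h_H(f)$ for the logarithm of the spectral radius of its action on $H_*(M,\Real)$. In 1974 Shub~\cite{Shub} proposed the following relation between them.

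\medskip
{\bf Entropy Conjecture}: If $f$ is of class $C^1$, then $h_{top}(f)\geq h_H(f)$.
\medskip

Yomdin~\cite{Yom} proved the inequality for $C^\infty$ maps, and Liao, Viana and Yang~\cite{LVY} for $C^1$ diffeomorphisms away from homoclinic tangencies. A noninvertible $C^1$ counterexample has recently been announced~\cite{OAI}. For finite $r$, Yomdin's theorem covers a dense but meager set of $C^r$ maps. Since entropy can drop under perturbation, it says nothing about the typical one. For that, one needs a source of entropy which persists.

Hyperbolic sets are such a source. Rold\'an~\cite{Rol} asked when they account for the homological entropy, with unstable index equal to the homological degree in which $h_H(f)$ is attained. He answered this for a class of partially hyperbolic diffeomorphisms of tori, and raised the possibility of an answer on a large set of systems. On surfaces, horseshoes carry all the entropy of every $C^2$ diffeomorphism, by a theorem of Katok~\cite{Kat}. In higher dimensions there are smooth diffeomorphisms with $h_H(f)>0$ and no hyperbolic set at all. This leaves the following problem.

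\medskip
{\bf Basic Question}: Do the horseshoes of a generic $C^r$ diffeomorphism carry all of its topological entropy? Do they carry at least $h_H(f)$?
\medskip

We answer both parts affirmatively, in every dimension and for every $1\le r\le\infty$. No domination or partial hyperbolicity is assumed. The proof also applies to conservative systems. In particular it answers a question of Buzzi, Crovisier and Fisher~\cite[\S1.2]{BCF}, who proved the first part for $C^1$-generic conservative diffeomorphisms without a dominated splitting and asked about those which have one.

The difficulty comes from zero Lyapunov exponents. An error made in a neutral direction is never absorbed, so pseudo-orbits cannot be shadowed. We use positive entropy to correct such errors. There are exponentially many orbit segments with almost the same endpoints. For a randomly perturbed diffeomorphism they receive different small displacements, and choosing among them cancels a given error to higher order. The perturbation is made once, at all scales simultaneously, before any measure is chosen. So we never have to follow a measure through a perturbation, and no closing lemma is used.

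Several ingredients have precedents. Grouping orbit segments by their endpoints is part of Katok's construction. Keeping a disk inside a region by choosing among branches is the mechanism of blenders~\cite{BD}, which were related to entropy in~\cite{ACW}. Obtaining a covering property from many independent local perturbations goes back to Moreira and Yoccoz~\cite{MY}. Lemma~\ref{l:switch} adapts an encoding argument from Boolean complexity; see~\cite{Raz,GSTW}.

\section{Presentation of Results}

\subsection{Precise Setting}

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge2$. We treat three cases at once. In each of them we have a group $\D^r$ of $C^r$ diffeomorphisms, a linear group $\mathsf G$ and a subspace $\fa\subset\Real^d$.
\begin{enumerate}
\item {\em General case}: $\D^r=\Diff^r(M)$, $\mathsf G=GL(d,\Real)$ and $\fa=\Real^d$.
\item {\em Symplectic case}: $\D^r$ preserves a smooth symplectic form, $\mathsf G$ is the symplectic group, and $\fa=\{s: s_i+s_{d+1-i}=0\text{ for all }i\}$.
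\item {\em Volume case}: $\D^r$ preserves a smooth volume form, $\mathsf G=SL(d,\Real)$, and $\fa=\{s:\sum s_i=0\}$.
\end{enumerate}
The {\em spectrum} of an ergodic measure $\mu$ is the vector $\lambda(\mu)\in\fa$ of its Lyapunov exponents, listed in decreasing order with multiplicity.

A {\em horseshoe} is a transitive, locally maximal hyperbolic Cantor set. Its {\em index} is the dimension of its unstable bundle. We put
\[h_{hor}(f)=\sup\{h_{top}(f\mid\Lambda):\ \Lambda\text{ is a horseshoe of }f\},\]
with $h_{hor}(f)=0$ if there is no horseshoe.

\begin{defn}
An ergodic measure $\mu$ is {\em approximated by horseshoes} if for every weak$^*$ neighborhood $\V$ of $\mu$ and every $h<h_\mu(f)$ there is a horseshoe of entropy greater than $h$ all of whose invariant probability measures belong to $\V$.
\end{defn}

\subsection{Statement of Results}

\begin{thma}
Let $1\le r\le\infty$; in the volume case let $r=1$ or $r=\infty$. There is a residual subset of $\D^r$ every element $f$ of which has the following properties:
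\begin{enumerate}
\item Every ergodic measure of positive entropy is approximated by horseshoes.
\item $h_{top}(f)=h_{hor}(f)$.
\item $h_{hor}(f)\geq h_H(f)$. In particular, $f$ satisfies the entropy conjecture.
\end{enumerate}
\end{thma}

Theorem A follows from a stronger property of a dense set of diffeomorphisms: the spectrum of any measure of positive entropy can be moved in every direction without changing the diffeomorphism.

\begin{thmb}
Let $f\in\D^\infty$ and $3\le r<\infty$. Every $C^r$ neighborhood of $f$ contains some $g\in\D^r$ which is a $C^r$ limit of elements of $\D^\infty$ and has the following property. Let $\mu$ be any ergodic measure of $g$ with $h_\mu(g)>0$. Then:
\begin{enumerate}
\item For every weak$^*$ neighborhood $\V$ of $\mu$ and every $h<h_\mu(g)$ there is $\eta>0$ such that each $\lambda\in\fa$ with $\abs{\lambda-\lambda(\mu)}<\eta$ is, up to order, the spectrum of an ergodic measure $\nu\in\V$ of $g$ with $h_\nu(g)>h$.
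\item $\mu$ is approximated by horseshoes. In the general and volume cases, if $\mu$ has $u$ positive and $c$ zero exponents, their index can be prescribed to be any of $u,u+1,\dots,u+c$.
\end{enumerate}
\end{thmb}

The method also applies to noninvertible maps. It shows that counterexamples such as the one in~\cite{OAI} form a meager set.

\begin{thmc}
Let $1\le r\le\infty$. For every $\delta>0$, the inequality $h_{top}(f)>h_H(f)-\delta$ holds on an open and dense subset of $C^r(M,M)$. Hence the entropy conjecture is true for generic $C^r$ self-maps of $M$.
\end{thmc}

\section{Definitions and Notations}

This section collects the known results that we use, and describes an extension of the dynamics in which Lyapunov exponents become speeds of translation.

\subsection{Entropy}

We refer to~\cite{Wal} for the variational principle and other basic facts. Birkhoff sums are denoted by $S_n$, and $B_n(x,\eps)$ is the open Bowen ball.

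\medskip
{\em Local Entropy}: For an invariant probability $\mu$ of $f\in\Diff^1(M)$, the function
\[x\mapsto\lim_{\eps\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu(B_n(x,\eps))\]
is almost everywhere invariant and has integral $h_\mu(f)$. This is the Brin--Katok theorem~\cite{BK}.

\medskip
{\em Horseshoes}: A horseshoe has a continuation for all $C^1$-close diffeomorphisms, and the conjugacy is close to the inclusion. So $h_{hor}$ is lower semicontinuous in the $C^1$ topology. We use Katok's theorem~\cite{Kat} in the following form, proved in arbitrary dimension in~\cite{ACW}.

\begin{thm}[Katok]\label{t:katok}
An ergodic measure of a $C^2$ diffeomorphism with positive entropy and no zero exponent is approximated by horseshoes whose index is the number of its positive exponents.
\end{thm}

\subsection{Some tools}\label{s:tools}

{\em Smoothing}: $\D^\infty$ is dense in $\D^r$ for the values of $r$ in Theorem A. This is due to Zehnder~\cite{Zeh} in the symplectic case and to Avila~\cite{Avi} in the volume case.

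\medskip
{\em The Frame Extension}: In the symplectic case we use the form $\sum_{i\le d/2}dx_i\wedge dx_{d+1-i}$ on $\Real^d$. Then in all cases $\mathsf G=\mathsf{KAN}$, where the factors consist of the orthogonal, the positive diagonal and the unipotent upper triangular matrices of $\mathsf G$. The logarithm identifies $\mathsf A$ with $\fa$.

Let $X$ be the quotient by $\mathsf N$ of the principal $\mathsf G$-bundle of frames of $M$. Fix a Riemannian metric compatible with the given form, and let $\widehat M$ be the compact $\mathsf K$-bundle of orthonormal frames. Then $X=\widehat M\times\fa$, and we give $X$ a product metric. The derivative of $g\in\D^r$ induces a $C^{r-1}$ diffeomorphism
\[\tilde g\colon X\to X,\qquad \tilde g(y,s)=(\hat g(y),\,s+\psi(y)),\]
which commutes with the translations by $\fa$. Vector fields $V$ preserving the given form lift in the same way to fields $\tilde V$ on $X$.

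In the frames $y$ and $\hat g(y)$, the matrix of $Dg$ is triangular with diagonal entries $e^{\psi_i(y)}$. The exponents of a triangular cocycle are the averages of the logarithms of its diagonal entries~\cite{BP}. Hence, if $\hat\nu$ is an ergodic measure of $\hat g$ which projects to $\nu$, then
\begin{equation}\label{e:spec}
\int\psi\,d\hat\nu=\lambda(\nu)\quad\text{up to a permutation of the coordinates.}
\end{equation}
The permutation can be chosen to preserve $\fa$, since every vector of $\fa$ can be put in decreasing order by such a permutation.

\medskip
{\em Pesin Estimates}: Consider a bounded finite-dimensional linear cocycle over an invertible ergodic system. Let $E$ be the sum of the Oseledets spaces with positive exponent, and $F$ the sum of the others. Along the orbit of a point $y$, write $E_t\oplus F_t$ for this splitting at time $t$, $\pi^E_t,\pi^F_t$ for the projections, and $A_{t,s}$ for the cocycle from time $s$ to time $t\ge s$. Let $A_{s,t}\colon E_t\to E_s$ be the inverse of $A_{t,s}|E_s$. There is $\chi>0$ such that for almost every $y$ and every $\theta>0$ there is $C(y,\theta)$ with
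\begin{equation}\label{e:pesin}
\norm{A_{t,s}\pi^F_s}+e^{\chi(t-s)}\norm{A_{s,t}\pi^E_t}\le C(y,\theta)\,e^{\theta(|s|+|t|)}
\qquad\text{for all }s\le t\text{ in }\Int.
\end{equation}
See~\cite{BP}. The statement remains true when the linear maps are not invertible, in which case $A_{t,s}F_s\subset F_t$; see~\cite{FLQ,DF}.

\section{Examples}

We compare Theorem A with the cases known before, and record some consequences.

\subsection{Diffeomorphisms without horseshoes}

The product of a linear Anosov map of $\Toro^2$ and the identity of the circle has $h_{hor}=0<h_H$. Herman~\cite{Her} constructed an analytic minimal diffeomorphism of positive entropy. On every closed manifold of dimension at least three, Lin and Tian~\cite{LT} constructed smooth diffeomorphisms with a single ergodic measure of positive entropy. So genericity cannot be dropped from Theorem A, even for $r=\infty$.

\subsection{One-dimensional center}

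Rold\'an~\cite{Rol} treats a class of diffeomorphisms of tori with one-dimensional center, by showing that measures of large entropy are hyperbolic. Nonhyperbolic measures were approximated by horseshoes by D\'iaz, Gelfert and Santiago~\cite{DGS} and by Yang and Zhang~\cite{YZ}, for partially hyperbolic diffeomorphisms with one-dimensional center, under hypotheses which include minimality of the strong foliations.

\subsection{Absence of domination}

For $C^1$-generic diffeomorphisms, Buzzi, Crovisier and Fisher~\cite{BCF} proved the approximation by horseshoes of ergodic measures whose support has no dominated splitting. Their perturbations are specific to the $C^1$ topology.

\subsection{Intermediate entropies and periodic points}

Let $f$ be as in Theorem A. The usual properties of horseshoes give three conclusions. First, every number in $[0,h_{top}(f))$ is the entropy of an ergodic measure. Thus Katok's intermediate entropy conjecture, disproved in~\cite{LT}, holds generically. Second,
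\[\limsup_{n\to\infty}\tfrac1n\log\#\operatorname{Fix}(f^n)\ge h_{top}(f).\]
Third, every ergodic measure of positive entropy is a limit of measures on hyperbolic periodic orbits. For such measures this is the generic conclusion of Ma\~n\'e's $C^1$ ergodic closing lemma, now in every $C^r$ topology.

\subsection{Symplectic and Hamiltonian diffeomorphisms}

Let $f$ be a symplectomorphism of $\Toro^d$ whose action on $H_1$ is hyperbolic. This action is symplectic, so $h_H(f)$ is attained in degree $d/2$, which is also the index of every horseshoe. Hence Rold\'an's question, including its requirement on the index, has a positive answer for generic such $f$.

Theorem A also holds in the group of $C^\infty$ Hamiltonian diffeomorphisms (Remark~\ref{r:ham}). On a closed monotone symplectic manifold, \c Cineli, Ginzburg and G\"urel~\cite{CGG} proved that the barcode entropy of such a map lies between $h_{hor}$ and $h_{top}$. So barcode entropy equals topological entropy $C^\infty$-generically, in every dimension. Without genericity this equality can fail~\cite{Cin}.

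\section{Proof of Theorem A}

Here we deduce Theorem A from Theorem B. Let $\mathcal K\subset\Diff^1(M)$ be the set of diffeomorphisms all of whose ergodic measures of positive entropy are approximated by horseshoes.

\begin{prop}\label{p:Gdelta}
$\mathcal K$ is a countable intersection of $C^1$-open sets.
\end{prop}

\begin{proof}
Let $\V$ be an open set of probability measures, $h>0$ and $l\ge1$. Let $\mathcal F_l(\V,h)$ be the set of $f$ which have an invariant probability $\mu$ and a compact set $K$ with $\mu(K)\ge1/2$ such that
\[\frac1n\sum_{t<n}\delta_{f^tx}\in\overline\V\quad\text{and}\quad\mu(B_n(x,1/l))\le e^{-hn}
\qquad\text{for all }x\in K,\ n\ge l.\]
This set is closed. Indeed, let $f_i\to f$, and pass to a subsequence so that $\mu_i\to\mu$ and $K_i\to K$ in the Hausdorff topology. Then $\mu(K)\ge1/2$, and the first condition passes to the limit. So does the second: if $K_i\ni x_i\to x$, any open set with closure in $B_n(x,1/l)$ eventually lies in the corresponding Bowen ball of $f_i$ at $x_i$.

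If $f$ has an ergodic measure in $\V$ of entropy greater than $h$, then $f\in\mathcal F_l(\V,h)$ for some $l$, by the theorems of Birkhoff and Brin--Katok.

Conversely, let $f\in\mathcal F_l(\V,h)$, and let $\mu'\le2\mu$ be the normalized restriction of $\mu$ to $\bigcup_{t\in\Int}f^tK$. The local entropy of $\mu'$ is at least $h$ on $K$, hence almost everywhere. Almost all ergodic components of $\mu'$ lie in $\overline\V$. So $f$ has an ergodic measure in $\overline\V$ of entropy at least $h$.

Let $\mathcal H(\V',h')$ be the open set of diffeomorphisms having a horseshoe of entropy greater than $h'$ whose invariant measures all lie in $\V'$. The last two paragraphs show that
\[\mathcal K=\bigcap\Big(\mathcal H(\V',h')\cup\big(\Diff^1(M)\setminus\mathcal F_l(\V,h)\big)\Big).\]
The intersection is over all $l$, all rationals $0<h'<h$, and all $\V,\V'$ in a countable base with $\overline\V\subset\V'$.
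\end{proof}

\begin{proof}[Proof of Theorem A]
Write $\mathcal K=\bigcap\mathcal O_i$ with each $\mathcal O_i$ open in the $C^1$ topology. The diffeomorphisms $g$ of Theorem B belong to $\mathcal K$, so their smooth approximations eventually belong to $\mathcal O_i$. The finite order of smoothness in Theorem B is arbitrary. Hence $\mathcal O_i\cap\D^\infty$ is dense in $\D^\infty$, and therefore in $\D^r$. This proves that (1) holds on a residual set. Item (2) follows from (1) and the variational principle.

By Yomdin's theorem, $h_{hor}=h_{top}\ge h_H$ on $\mathcal K\cap\D^\infty$. This set is dense in $\D^\infty$ by Baire's theorem, hence dense in $\D^r$. Since $h_{hor}$ is lower semicontinuous and $h_H$ is locally constant, each set $\{h_{hor}>h_H-1/k\}$ is open and dense in $\D^r$. This proves (3).
\end{proof}

\begin{rem}\label{r:ham}
In the symplectic case, the smooth approximations of $g$ constructed below are compositions of $f$ with Hamiltonian diffeomorphisms. So each $\mathcal O_i$ is also dense in the group of $C^\infty$ Hamiltonian diffeomorphisms.
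\end{rem}

\section{Proof of Theorem B}

In \S\ref{s:random}--\S\ref{s:steer} we construct a random perturbation of $f$ and prove that it almost surely has a steering property. No invariant measure appears there. In \S\ref{s:rich}--\S\ref{s:end} we apply this property to an arbitrary measure of positive entropy.

Fix $f$ and $r$, and put $q=r+100$. Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $f$, $r$ and the geometry of $M$. To an integer $j$, called the {\em scale}, we attach the numbers
\[R=R_j=e^{-j},\qquad a=a_j=e^{-qj},\qquad L=L_j=e^{\eps j}.\]
The parameter $\eps$ ranges over $\{\frac1{10},\frac1{11},\dots\}$, so that $L\le a^{-0.001}$. The perturbation does not depend on $\eps$, but the meaning of ``$j$ large'' may.

\subsection{The random perturbation}\label{s:random}

Let $P_j\subset M$ be a maximal $R$-separated set. We regard the $P_j$ as disjoint index sets. Put $d_1=d+\dim\mathsf G$. For $j$ large and $p\in P_j$ there are smooth vector fields $V_{p,\zeta}$, linear in $\zeta\in\Real^{d_1}$, with the following properties.
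\begin{itemize}
\item[(V1)] $V_{p,\zeta}$ is supported in $B(p,3R)$, its flow lies in $\D^\infty$, and $\norm{V_{p,\zeta}}_{C^k}\le CR^{-k}\abs\zeta$ for $0\le k\le r+1$.
\item[(V2)] If $z\in X$ lies above $B(p,2R)$, the map $\zeta\mapsto\tilde V_{p,\zeta}(z)\in T_zX$ has norm at most $C$ and has a right inverse of norm at most $C$.
\end{itemize}
To construct them, use a finite atlas in which the given form is standard. Start with the affine field $b+H(x-p)$, where $\zeta=(b,H)\in\Real^d\times\operatorname{Lie}(\mathsf G)$, and cut it off between $B(p,2R)$ and $B(p,3R)$. In the conservative cases, cut off instead a polynomial Hamiltonian or a polynomial primitive $(d-2)$-form vanishing at $p$. This gives (V1). The affine group acts transitively on frames and commutes with the translations by $\fa$, so (V2) follows from the compactness of $\widehat M$.

Fix a large $j_*$. For $j\ge j_*$ and $p\in P_j$, choose $\omega_p\in[-2j^2,2j^2]^{d_1}$ independently, with density proportional to $e^{-\abs{\omega_p}_1}$. Let $(\Omega,\Prob)$ be the resulting compact probability space. Since $\#P_j\le Ce^{dj}$, the Borel--Cantelli lemma shows that almost surely
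\begin{equation}\label{e:inner}
\abs{\omega_p}_\infty\le j^2\quad\text{for all large $j$ and all }p\in P_j.
\end{equation}
Let $\Phi_j$ be the time-one map of $a_j\sum_{p\in P_j}V_{p,\omega_p}$, and define
\[f_\omega=\lim_{J\to\infty}f\circ\Phi_{j_*}\circ\Phi_{j_*+1}\circ\dots\circ\Phi_J.\]
The supports at each scale have bounded overlap, so $d_{C^k}(\Phi_j,Id)\le Cj^2aR^{-k}$ for $k\le r+1$. These bounds are summable. Hence the compositions are bounded in $C^{r+1}$ and converge in $C^r$, uniformly in $\omega$. The map $\omega\mapsto f_\omega\in\D^r$ is continuous, and its image is as close to $f$ as we wish if $j_*$ is large. The lifts $\tilde f_\omega$ have uniformly bounded first and second derivatives.

We write $\omega+\zeta1_p$ for the result of adding $\zeta$ to the coordinate $\omega_p$.

\begin{lem}\label{l:kick}
Let $j$ be large and $\omega,\omega'\in\Omega$.
\begin{enumerate}
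\item If $\omega'$ differs from $\omega$ only at coordinates $p\in P_j$ with $d(p,x)>5R$, then $f_{\omega'}=f_\omega$ on $B(x,R)$.
\item If $\omega'=\omega+\zeta1_p$ with $p\in P_j$, then $\tilde f_{\omega'}=\tilde f_\omega\circ\tilde\kappa$, where
\[d_{C^1}(\tilde\kappa,Id)\le Ca^{0.95},\qquad \exp_z^{-1}\tilde\kappa(z)=a\tilde V_{p,\zeta}(z)+O(a^{1.9}).\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi=\Phi_{j+1}\circ\Phi_{j+2}\circ\cdots$, and let $\Phi_j'$ correspond to $\omega'$. Under $\phi$ and then the flows of scale $j$, the points of $B(x,R)$ remain in $B(x,2R)$. In case (1) the two vector fields agree there, which proves (1).

For (2), take $\kappa=\phi^{-1}\Phi_j^{-1}\Phi_j'\phi$. The lifts of its four factors are $O(j^2aR^{-2})$-close to the identity in $C^1$, and the two lifted fields satisfy the same $C^1$ bound. This bound is less than $a^{0.95}$. In local coordinates, and up to $O(a^{1.9})$, the displacements of such maps add under composition and change sign under inversion, and the displacement of a time-one map is the vector field. The contributions of $\phi$ and $\phi^{-1}$ cancel, and the difference of the two fields is $a\tilde V_{p,\zeta}$.
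\end{proof}

\subsection{Disks and regular segments}

A {\em plane} is a pair $\Pi=(z,E)$, where $z\in X$ and $E$ is a nonzero subspace of $T_zX$. The space of planes is the product of $\fa$ and a compact space. We give it a product Riemannian distance which dominates the distance between base points. Planes of different dimensions are never close.

\begin{defn}
A {\em $j$-disk at} $\Pi=(z,E)$ is a set
\[\{\exp_z(v+\varphi(v)):\ v\in E,\ \abs v\le a^{0.75}\},\]
where $\varphi$ takes values in $E^\perp$ and $\Lip\varphi\le a^{0.5}$. Its {\em height} is $\abs{\varphi(0)}$ and its {\em center} is $\exp_z\varphi(0)$. A {\em wide $j$-disk} is defined in the same way, with radius $a^{0.7}$ and $\Lip\varphi\le a^{0.6}$.
\end{defn}

If $0.95\le j'/j\le1.05$, a wide $j$-disk contains a $j'$-disk at the same plane with the same height.

\begin{defn}
An orbit segment $z_0,\dots,z_n$ of $\tilde f_\omega$, with $1\le n\le j^2$, is {\em $j$-regular} if it carries splittings $T_{z_t}X=E_t\oplus F_t$, $E_t\neq0$, such that the derivative maps $E_t$ isomorphically to $E_{t+1}$, maps $F_t$ into $F_{t+1}$, and in the notation of \S\ref{s:tools}
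\[\norm{A_{t,s}\pi_s^F}\le L,\quad\norm{A_{s,t}\pi^E_t}\le L\quad(0\le s\le t\le n),\qquad\norm{A_{0,n}|E_n}\le a.\]
It is {\em simple} if the projections $x_0,\dots,x_n\in M$ are at mutual distances greater than $10R$.
\end{defn}

The next lemma is a graph transform along such a segment. It allows one displacement $w$, applied at a time $t_*$. We write $A_t=A_{t+1,t}$.

\begin{lem}\label{l:graph}
Let $j$ be large and let $z_0,\dots,z_n$ be $j$-regular. Let $0\le t_*<n$ and $w\in T_{z_{t_*}}X$ with $\abs w\le a^{0.9}$. Put $w_{t_*}=w$, and $w_t=0$ for $t\ne t_*$. Let $G\colon X\to X$ satisfy, for $0\le t<n$ and $\abs\xi\le a^{0.68}$,
\begin{equation}\label{e:chart}
\begin{gathered}
\exp_{z_{t+1}}^{-1}G(\exp_{z_t}\xi)=A_t\xi+A_tw_t+Q_t(\xi),\\
\abs{Q_t(0)}\le a^{1.5},\qquad\Lip Q_t\le a^{0.66}.
\end{gathered}
\end{equation}
Let $\Pi,\Pi'$ be within $a^2$ of $(z_0,E_0)$ and $(z_n,E_n)$ respectively. Let $\Delta$ be a $j$-disk at $\Pi$ of height at most $a$, whose center is within $a^2$ of $\exp_{z_0}b$, where $\abs b\le2a$. Put
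\[b'=A_{n,0}\pi_0^Fb+A_{n,t_*}\pi^F_{t_*}w.\]
Then there is a wide $j$-disk at $\Pi'$ of height at most $2\abs{b'}+a^{1.1}$, each point of which is $G^n(z)$ for some $z\in\Delta$ with $d(G^tz,z_t)\le a^{0.68}$ for $0\le t\le n$.
\end{lem}

By the bound on second derivatives, \eqref{e:chart} holds with $w=0$ whenever $d_{C^1}(G,\tilde f_\omega)<a^2$.

\begin{proof}
The change between the exponential charts of two $a^2$-close planes is $O(a^2)$-close in $C^1$ to a linear isometry carrying one plane to the other. So in the chart at $z_0$ the disk $\Delta$ is parametrized by $v\mapsto v+\vartheta(v)$, where $v\in E_0$, $\abs v\le a^{0.75}$, $\Lip\vartheta\le2a^{0.5}$ and $\vartheta(0)=b+O(a^2)$. The map $\pi_0^E\vartheta$ is $2La^{0.5}$-Lipschitz and has size at most $3La$ at $0$. We apply the Lipschitz inverse function theorem to $Id+\pi^E_0\vartheta$. It shows that $\Delta$ contains the graph of a map $\varphi_0$ from the ball of radius $a^{0.8}$ in $E_0$ to $F_0$, with
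\[\Lip\varphi_0\le a^{0.45},\qquad\abs{\varphi_0(0)-\pi_0^Fb}\le CL^2a^{1.5}.\]
In particular $\abs{\varphi_0-\pi^F_0b}\le a^{1.2}$ on this ball.

Given $v\in E_n$ with $\abs v\le a^{0.69}$, consider the equations, for $0\le t\le n$,
\[\xi_t=A_{t,n}v+A_{t,0}\varphi_0(\pi_0^E\xi_0)+\sum_{s<t}A_{t,s+1}\pi^F_{s+1}u_s-\sum_{t\le s<n}A_{t,s+1}\pi^E_{s+1}u_s,\]
where $u_s=A_sw_s+Q_s(\xi_s)$. A solution satisfies $\xi_{t+1}=A_t\xi_t+u_t$. So it is an orbit of $G$, which starts on the graph of $\varphi_0$ and has $\pi_n^E\xi_n=v$.

We work on the set of sequences with $\max\abs{\xi_t}\le a^{0.68}$ and $\abs{\pi_0^E\xi_0}\le a^{0.8}$. As $n\le L$, on this set $\sum\abs{Q_s(\xi_s)}\le2La^{1.34}$ and $\sum\abs{u_s}\le Ca^{0.9}$. The right-hand side therefore has norm at most $La^{0.69}+CL^2a^{0.9}$. At $t=0$, its $E_0$-component has norm at most $a\abs v+CLa^{0.9}$. So the right-hand side maps the set to itself. Its Lipschitz constant in $\xi$ is at most $L^2a^{0.45}+L^2a^{0.66}<1/2$, and there is a unique solution.

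Let $\xi,\xi'$ be the solutions for $v,v'$. The equations give, successively,
\begin{align*}
\max\abs{\xi_t-\xi_t'}&\le2L\abs{v-v'},\\
\abs{\pi_0^E(\xi_0-\xi_0')}&\le(a+2L^3a^{0.66})\abs{v-v'},\\
\abs{\pi_n^F(\xi_n-\xi_n')}&\le a^{0.65}\abs{v-v'}.
\end{align*}
They also give $\pi^F_n\xi_n=b'+O(La^{1.2})$. Hence, in the chart of $\Pi'=(z',E')$, the endpoints are parametrized by $v\mapsto v+\vartheta'(v)$, where $v\in E'$, $\abs v\le a^{0.69}$, $\Lip\vartheta'\le2a^{0.65}$ and
\[\abs{\vartheta'(0)}\le\abs{b'}+O(La^{1.2})\le a^{0.85}.\]
The Lipschitz inverse function theorem, now with the orthogonal projection onto $E'$, gives a wide $j$-disk of height at most $2\abs{\vartheta'(0)}$.
\end{proof}

\subsection{A counting lemma}

The following lemma says that an event with short certificates is very unlikely to fail when there are many ways to make it hold.

\begin{lem}\label{l:switch}
Let $P$ be a finite set and $I\subset\Real^{d_1}$ a cube. Give $I^P$ the probability with density proportional to $\exp(-\sum_p\abs{\omega_p}_1)$. Let $Z\subset[-1,1]^{d_1}$ be finite. Let $\Su\subset I^P$ be a Borel set such that each $\omega\in\Su$ has a {\em certificate}: a set of at most $m$ coordinates such that every point agreeing with $\omega$ on them belongs to $\Su$.

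Call $p$ {\em pivotal} for $\omega\notin\Su$ if $\omega+\zeta1_p\in\Su$ for some $\zeta\in Z$. Let $\mathcal B$ be the set of $\omega\notin\Su$ with at least $K$ pivotal coordinates. If $k,K$ are positive integers with $K\ge2k^2m$, then
\[\Prob(\mathcal B)\le2\left(\frac{e^{d_1}km\,\#Z}{K}\right)^k.\]
\end{lem}

\begin{proof}
For $S\subset P$ with $\#S=k$ and $\zeta\in Z^S$, let $\mathcal B_{S,\zeta}$ be the set of $\omega\in I^P\setminus\Su$ such that $\omega+\zeta|_{S'}\in\Su$ for every nonempty $S'\subset S$.

Each $\omega\in\mathcal B$ belongs to at least $K^k/(2\,k!)$ of these sets. To see this, choose $K$ pivotal coordinates $p$, with corresponding vectors $\zeta_p$ and certificates $T_p$ for $\omega+\zeta_p1_p$. We have $p\in T_p$, because $\omega\notin\Su$. At most $k^2mK^{k-1}\le K^k/2$ of the $k$-tuples of these coordinates have $p_i\in T_{p_{i'}}$ for some $i\neq i'$. Each remaining tuple consists of $k$ distinct points, forming a set $S$. If $p\in S'\subset S$, then $\omega+\zeta|_{S'}$ agrees with $\omega+\zeta_p1_p$ on $T_p$, and so belongs to $\Su$. Thus $\omega\in\mathcal B_{S,\zeta}$.

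On the other hand, each $\omega'$ belongs to at most $(m\,\#Z)^k$ of the translates $\mathcal B_{S,\zeta}+\zeta$. To see this, fix one certificate for each point of $\Su$, and suppose $\omega'=\omega+\zeta$ with $\omega\in\mathcal B_{S,\zeta}$. The certificate of $\omega'$ meets $S$, because $\omega\notin\Su$. So one point $p\in S$, together with $\zeta_p$, can be specified among $m\,\#Z$ possibilities. Subtract $\zeta_p1_p$ and repeat the argument with $S\setminus\{p\}$. After $k$ steps $(S,\zeta)$ is determined.

Translation by $\zeta$ changes the density by a factor of at most $e^{d_1k}$. Therefore
\[\frac{K^k}{2\,k!}\,\Prob(\mathcal B)\le\sum_{S,\zeta}\Prob(\mathcal B_{S,\zeta})\le e^{d_1k}\sum_{S,\zeta}\Prob(\mathcal B_{S,\zeta}+\zeta)\le(e^{d_1}m\,\#Z)^k.\qedhere\]
\end{proof}

\subsection{Steering}\label{s:steer}

For each $j$, partition the space of planes into Borel sets of diameter at most $a^2$, called {\em boxes}, so that each unit ball meets at most $a^{-C}$ of them. Translate a $j$-regular segment so that $z_0\in\widehat M\times\{0\}$. Its {\em type} is then $\tau=(n,\mathsf B,\mathsf B')$, where $\mathsf B$ and $\mathsf B'$ are the boxes containing $(z_0,E_0)$ and $(z_n,E_n)$. The $\fa$-coordinate of $z_n$ is $O(j^2)$. So all types of scale $j$ belong to a list of at most $e^{C_1j}$ elements, where the list and $C_1$ do not depend on $\omega$ or $\eps$.

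A point $p\in P_j$ is {\em visited by} $\tau$ if some simple $j$-regular segment of $\tilde f_\omega$ of type $\tau$ has $d(x_t,p)\le R$ for some $t<n$. The type is {\em spread} if it visits at least $L^{10d_1+2}$ points. Put
\[\rho_j=a_jL_j^{-2}.\]
Below, maps $G\colon X\to X$ are understood to be $C^1$ and to commute with translations.

\begin{prop}\label{p:steer}
For almost every $\omega$, every $\eps$ and all large $j$, the following holds. Let $\tau=(n,\mathsf B,\mathsf B')$ be spread, let $\Pi\in\mathsf B$, $\Pi'\in\mathsf B'$, and let $d_{C^1}(G,\tilde f_\omega)<a^2$. If $\Delta$ is a $j$-disk at $\Pi$ of height at most $\rho_j$, then $G^n(\Delta)$ contains a wide $j$-disk at $\Pi'$ of height at most $\rho_jL^{-6}$.
\end{prop}

\begin{proof}
There are countably many values of $\eps$, so we may fix one. Fix also $j$ and $\tau$. Partition the set of possible centers of $\Delta$ into at most $a^{-C}$ sets $U$ of diameter at most $a^2$, and fix $U$.

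Let $\mathcal C\subset\Omega$ be the set of $\omega$ for which the conclusion holds for all $\Pi,\Pi',G$ as in the statement and all $\Delta$ with center in $U$. Its complement is open, because a map $G$ which violates the conclusion remains within distance less than $a^2$ of $\tilde f_\omega$ when $\omega$ varies slightly.

Choose $m=O(j^2)$ so that any $j^2$ closed balls of radius $5R$ contain at most $m$ points of $P_j$. Let $\Su$ be the set of $\omega$ for which there is $T\subset P_j$, with $\#T\le m$, such that every parameter differing from $\omega$ only on $P_j\setminus T$ belongs to $\mathcal C$. The set $\Su$ is closed and contained in $\mathcal C$. When the coordinates outside $P_j$ are fixed, $T$ is a certificate in the sense of Lemma~\ref{l:switch}. Let $Z$ be an $L^{-10}$-dense subset of $[-1,1]^{d_1}$ with $\#Z\le CL^{10d_1}$.

\smallskip
{\em Claim.} Suppose $\abs{\omega_p}_\infty\le j^2$ and $p$ is visited by $\tau$. Then $\omega+\zeta1_p\in\Su$ for some $\zeta\in Z$.
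\smallskip

Take a simple regular segment of type $\tau$, translated as above, with $d(x_{t_*},p)\le R$. Choose $b$ with $\exp_{z_0}b\in U$ and $\abs b\le2\rho_j$. The displacement which would cancel $b$ is
\[w_*=-A_{t_*,0}\pi_0^Fb,\qquad\abs{w_*}\le2aL^{-1}.\]
By (V2), $w_*=a\tilde V_{p,\zeta_*}(z_{t_*})$ with $\abs{\zeta_*}\le C/L<1$. Take $\zeta\in Z$ within $L^{-10}$ of $\zeta_*$, and put $w=a\tilde V_{p,\zeta}(z_{t_*})$. Then $\abs{w-w_*}\le CaL^{-10}$.

Let $T$ be the set of points of $P_j$ within $5R$ of one of $x_0,\dots,x_{n-1}$. Let $\omega''$ differ from $\omega'=\omega+\zeta1_p$ only on $P_j\setminus T$. By Lemma~\ref{l:kick}(1), $f_{\omega''}=f_{\omega'}$ on each $B(x_t,R)$, $t<n$. Since the segment is simple, $d(x_t,p)>9R$ for $t\ne t_*$, and so $f_{\omega'}=f_\omega$ on $B(x_t,R)$ for these $t$. At time $t_*$ we use Lemma~\ref{l:kick}(2). As $a^{0.68}<R$, it follows that every $G$ with $d_{C^1}(G,\tilde f_{\omega''})<a^2$ satisfies \eqref{e:chart} with this $w$. In Lemma~\ref{l:graph} we now have
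\[b'=A_{n,t_*}\pi^F_{t_*}(w-w_*),\qquad2\abs{b'}+a^{1.1}\le CaL^{-9}\le\rho_jL^{-6}.\]
Thus $\omega''\in\mathcal C$, and the claim is proved.

\smallskip
Suppose that $\omega$ satisfies the bound \eqref{e:inner} at scale $j$, that $\tau$ is spread, and that $\omega\notin\Su$. By the claim, $\omega$ has at least $K=\lceil L^{10d_1+2}\rceil$ pivotal coordinates in $P_j$. We apply Lemma~\ref{l:switch} with $k=j$, conditionally on the coordinates outside $P_j$. The probability that $\omega\notin\Su$ has so many pivotal coordinates is at most
\[2(Cj^3L^{-2})^j\le e^{-\eps j^2}.\]
There are at most $e^{Cj}$ pairs $(\tau,U)$, and $\sum_je^{Cj-\eps j^2}<\infty$. The Borel--Cantelli lemma and \eqref{e:inner} complete the proof.
\end{proof}

From now on $g=f_\omega$, where $\omega$ satisfies Proposition~\ref{p:steer}. We show that $g$ has the property stated in Theorem B.

\subsection{Positive entropy produces spread types}\label{s:rich}

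Let $\mu$, $\V$ and $h$ be as in Theorem B. We may assume $h>0$.

Cover $M$ by finitely many small balls $B(c_i,r_i)$, let $\mathcal P$ be the partition they generate, and put $\varrho(x)=\min_i\abs{d(x,c_i)-r_i}$. Points at distance less than $\varrho(x)$ from $x$ lie in the same atom as $x$. By Fubini's theorem, $\log\varrho\in L^1(\mu)$ for almost all radii. We choose such radii, so small that $h_0=h_\mu(g,\mathcal P)>h$. Write $x_t=g^tx$, and let $x[s,t)$ be the {\em name} of $x$ between times $s$ and $t$, that is, the word formed by the atoms containing $x_s,\dots,x_{t-1}$.

Choose a continuous vector-valued function $\beta$ on $M$, with $\abs\beta\le1$ and $\int\beta\,d\mu=0$, and a number $0<\delta<\min\{1/3,h_0/2\}$, such that
\[\Big\{\nu:\ \Big|\int\beta\,d\nu\Big|\le4\delta\Big\}\subset\V,\qquad h_1:=(1-2\delta)(h_0-\delta)>h.\]

Let $\hat\mu$ be an ergodic lift of $\mu$ to $\widehat M$. The derivative of $\tilde g$ defines a cocycle over $(\hat g,\hat\mu)$, with $E$, $F$ and $\chi$ as in \eqref{e:pesin}. This cocycle has $Dg$ as a quotient, so $E\ne0$ by Ruelle's inequality. Take $\ell\ge1$ with $\Lip g\le e^\ell$. Finally, fix $\eps$ and an integer $\Gamma\ge1$ such that
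\begin{equation}\label{e:param}
(10d_1+2)\eps\le\frac{h_0}{10\ell},\qquad\chi\Gamma\ge q+1,\qquad\delta\Gamma\ge2C_1.
\end{equation}

\begin{lem}\label{l:names}
Let $h'<h_0$ and $c>0$. For each large $n$ and each word $v$ of length at most $cn$, let $W(n,v)$ be a set of at most $e^{h'n}$ words of length $n$. Then, for $\mu$-almost every $x$ and all large $n$,
\[x[t,t+n)\notin W(n,x[0,t))\qquad\text{for all }0\le t\le cn.\]
\end{lem}

\begin{proof}
Take $h'<h''<h_0$, and identify names with cylinders. By the Shannon--McMillan--Breiman theorem, for almost every $x$, all large $n$ and all $t\le cn$,
\[\mu(x[0,t+n))\le e^{-h''n}\mu(x[0,t)).\]
For given $n$ and $t$, the points satisfying this inequality and $x[t,t+n)\in W(n,x[0,t))$ form a set of measure at most $e^{(h'-h'')n}$. These bounds are summable over $n$ and $t\le cn$.
\end{proof}

Let $y\in\widehat M$ lie above $x$, and write $y_t=\hat g^ty$. We say that $y$ is {\em $(j,n)$-regular} if the segment of length $n$ starting at $(y,0)$ is $j$-regular for the Oseledets splitting. It is {\em $(j,n)$-good} if, in addition, this segment is simple, $\varrho(x_t)\ge e^{-j/4}$ for $0\le t\le n$, and $\abs{S_n\beta(x)}\le\delta n$. It is {\em $(j,n)$-rich} if it is good and the good points of the same type have at least $e^{(h_0-\delta)n}$ distinct names of length $n$.

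\begin{lem}\label{l:rich}
\begin{enumerate}
\item If $j$ is large and $n\ge\Gamma j$, the type of a $(j,n)$-rich point is spread.
\item Let $\Gamma'\ge\Gamma$. For $\hat\mu$-almost every $y$, all large $j$ and all $\Gamma j\le n\le\Gamma'j$, the point $y_t$ is $(j,n)$-regular for $\abs t\le\Gamma'j$, and $(j,n)$-rich for $0\le t\le\Gamma'j$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $m=\lfloor j/(2\ell)\rfloor$. Two points at distance at most $10R$ remain at distance less than $e^{-j/4}$ for $m$ iterates.

(1) Suppose the type visits $K$ points of $P_j$. For a good point of this type, record a point of $P_j$ within $R$ of each $x_{im}$ with $0\le im<n$. By the preceding observation and the bound on $\varrho$, the record determines the name. Hence $K^{2n/m}\ge e^{h_0n/2}$. By \eqref{e:param},
\[K\ge e^{h_0m/4}\ge e^{h_0j/(10\ell)}\ge L^{10d_1+2}.\]

(2) Regularity follows from \eqref{e:pesin} with $\theta<\eps/(4\Gamma')$, since $Le^{-\chi\Gamma j}\le a$. The conditions on $\beta$ and $\varrho$ follow from Birkhoff's theorem, which gives $S_t\beta(x)=o(t)$ and $\log\varrho(x_t)=o(t)$.

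Suppose $d(x_s,x_t)\le10R$ with $0\le s<t\le2\Gamma'j$. Then $x[t,t+m)=x[s,s+m)$. So $x[t,t+m)$ is the periodic continuation of a final part of $x[0,t)$, and there are at most $t=O(m)$ such words. Lemma~\ref{l:names} excludes this for large $j$. Thus the points $y_t$, $0\le t\le\Gamma'j$, are good.

Let $W(n)$ be the set of names of length $n$ of points which, for some $j\le n/\Gamma$, are $(j,n)$-good but not rich. Counting types and using \eqref{e:param}, we get
\[\#W(n)\le n\,e^{C_1n/\Gamma}e^{(h_0-\delta)n}\le e^{(h_0-\delta/3)n}\]
for large $n$. A second application of Lemma~\ref{l:names} shows that the points $y_t$ are rich.
\end{proof}

\subsection{Passing through the scales}

An error of fixed size is too large to survive a long nonuniform orbit segment. We therefore reduce it step by step at the beginning of the segment, until it is exponentially small in the total length.

Put $\gamma=3\eps/q$ and $\Gamma'=2\Gamma/(\gamma\delta)$. Choose $j_0$ so large that all the preceding statements apply to $j\ge j_0$, and that Lemma~\ref{l:rich}(2) holds for all $j\ge j_0$ on a set $Y_*$ with $\hat\mu(Y_*)>0$. We also require that $\beta$ varies by at most $\delta$ over distances at most $a_{j_0}^{0.68}$. Define
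\[j_{i+1}=\lceil(1+\gamma)j_i\rceil,\qquad t_i=\Gamma(j_0+\dots+j_{i-1})\le\Gamma j_i/\gamma.\]
Recall that $\rho_j=e^{-(q+2\eps)j}$. For $j_0$ large we have $j_{i+1}\le1.05\,j_i$ and $L_{j_i}^3\le\rho_{j_i}/\rho_{j_{i+1}}\le L_{j_i}^4$. Hence
\begin{equation}\label{e:ladder}
\rho_{j_i}L_{j_i}^{-6}\le\rho_{j_{i+1}},\qquad5L_{j_{i+1}}\rho_{j_{i+1}}\le\rho_{j_i}.
\end{equation}
A {\em disk of level $i$} is a $j_i$-disk of height at most $\rho_{j_i}$. Put $\sigma=a_{j_1}^2$ and $N_0=\lceil t_3/\delta\rceil$.

\begin{prop}\label{p:trans}
Let $N\ge N_0$ and $y,y_N\in Y_*$. Let $z=(y,s)$ for any $s\in\fa$, and let $\Pi_t=(\tilde g^tz,E_t)$. Let $\Pi'$ be within $\sigma$ of $\Pi_N$. Then every disk $\Delta$ of level $0$ at $\Pi_0$ has at least $e^{h_1N}$ subsets $\Delta_\alpha$ such that:
\begin{enumerate}
\item $\tilde g^N(\Delta_\alpha)$ is a disk of level $0$ at $\Pi'$.
\item The projections to $M$ of points of different $\Delta_\alpha$ are $(N,c_N)$-separated, where $c_N>0$ does not depend on $\Delta$, $z$ or $\Pi'$.
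\item $\abs{S_N\beta}\le4\delta N$ on the projection of each $\Delta_\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
We have two ways of moving a disk, both invariant under translation.

{\em Going up.} Consider the segment of a $(j_i,n)$-rich point, with $n\ge\Gamma j_i$. The image under $\tilde g^n$ of a disk of level $i$ at its initial plane contains a disk of level $i+1$ at its final plane. This follows from Lemma~\ref{l:rich}(1), Proposition~\ref{p:steer} and the first inequality in \eqref{e:ladder}.

{\em Going down.} Consider a $j_i$-regular segment with $i\ge1$, and two planes within $a_{j_i}^2$ of its initial and final planes. The image of a disk of level $i$ at the first plane contains a disk of level $i-1$ at the second, reached by orbits which stay within $a_{j_i}^{0.68}$ of the segment. This follows from Lemma~\ref{l:graph}, with $w=0$ and $\abs b\le2\rho_{j_i}$, and the second inequality in \eqref{e:ladder}.

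Let $k\ge2$ be maximal with $t_{k+1}\le\delta N$. Then $N<t_{k+2}/\delta\le\Gamma'j_k$. Put $s_i=t_i-t_1$. We divide $[0,N]$ into the intervals
\[[t_i,t_{i+1}]\ \ (0\le i<k),\qquad[t_k,N-s_k],\qquad[N-s_{i+1},N-s_i]\ \ (k>i\ge1).\]
The middle one has length $n\ge(1-2\delta)N\ge t_{k+1}\ge\Gamma j_k$.

Since $y\in Y_*$, the point $y_{t_i}$ is $(j_i,\Gamma j_i)$-rich. Going up $k$ times, we obtain a disk of level $k$ at $\Pi_{t_k}$.

The point $y_{t_k}$ is $(j_k,n)$-rich. Choose at least $e^{(h_0-\delta)n}\ge e^{h_1N}$ good points of its type with distinct names, indexed by $\alpha$. After translation, their segments begin and end within $a_{j_k}^2$ of $\Pi_{t_k}$ and $\Pi_{N-s_k}$. Going down along each of them gives a disk of level $k-1$ at $\Pi_{N-s_k}$.

Since $y_N\in Y_*$ and $s_{i+1}\le\Gamma'j_i$, the orbit of $z$ is $j_i$-regular on $[N-s_{i+1},N-s_i]$. We go down along these intervals, using $\Pi'$ as the last plane. For each $\alpha$ we obtain a disk of level $0$ at $\Pi'$.

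Let $\Delta_\alpha$ consist of the points of $\Delta$ which end in this disk and which stay within $a_{j_k}^{0.68}$ of the segment $\alpha$ during the middle interval. Then (1) holds. Two of the chosen segments lie in different atoms at some time, and are then at least $e^{-j_k/4}$ apart in $M$. This gives (2) with $c_N=e^{-j_k/4}/2$. The middle interval contributes at most $2\delta n$ to $\abs{S_N\beta}$, and the remaining times contribute at most $2\delta N$. This gives (3).
\end{proof}

\subsection{End of the proof}\label{s:end}

\begin{proof}[Proof of Theorem B]
Take $y\in Y_*$ for which Birkhoff's theorem holds for $\psi$ and for the indicator function of $Y_*$. Let $\Pi_t$ be the planes along the orbit of $(y,0)$. Let $T_i$ be the time of the $(iN_0)$-th return to $Y_*$, with $T_0=0$. Then $T_{i+1}-T_i\ge N_0$ and $T_i/i\to\bar T=N_0/\hat\mu(Y_*)$.

We write translations additively. The planes $\Pi_{T_i}-S_{T_i}\psi(y)$ lie in a compact set. After replacing $y$ by some $y_{T_i}$, we may therefore assume that
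\[d\big(\Pi_{T_l}-S_{T_l}\psi(y),\,\Pi_0\big)\le\sigma/2\qquad\text{for infinitely many }l.\]
Put $\eta=\sigma/(4\bar T)$, and let $\lambda\in\fa$ satisfy $\abs{\lambda-\int\psi\,d\hat\mu}<\eta$. Fix one of these $l$, so large that
\[v=\frac{T_l\lambda-S_{T_l}\psi(y)}{l}\in\fa\quad\text{satisfies}\quad\abs v\le\sigma/2.\]
Define planes $\Pi_i^*$ and times $T_i^*$ for all $i\ge0$ by
\begin{gather*}
\Pi^*_i=\Pi_{T_i}+iv,\qquad T^*_i=T_i\qquad(0\le i<l),\\
\Pi^*_{i+l}=\Pi^*_i+T_l\lambda,\qquad T^*_{i+l}=T^*_i+T_l.
\end{gather*}
For every $i$, the image of $\Pi_i^*$ after $T^*_{i+1}-T^*_i$ iterates is within $\sigma$ of $\Pi^*_{i+1}$. So we can start with any disk of level $0$ at $\Pi_0^*$ and apply Proposition~\ref{p:trans} indefinitely. Only finitely many lengths $N$ occur, so there is a common separation constant $c>0$.

After $i$ steps there are at least $e^{h_1T_i^*}$ branches. Continue each of them indefinitely and take a limit point of the corresponding initial conditions. We obtain at least $e^{h_1T_i^*}$ points whose projections to $M$ are $(T^*_i,c)$-separated. At every time $T_k^*$, their orbits are within distance $1$ of the base point of $\Pi_k^*$. Between consecutive such times they satisfy Proposition~\ref{p:trans}(3). Hence, for a constant $C'$ independent of $i$, their projections to $\widehat M$ belong to
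\[Y=\big\{y':\ \abs{S_n\psi(\hat g^ty')-n\lambda}\le C',\ \ \abs{S_n\beta(\hat g^ty')}\le4\delta n+C'\ \text{ for all }t,n\ge0\big\},\]
where $\beta$ is viewed as a function on $\widehat M$.

The set $Y$ is compact and forward invariant, and we have shown that its projection to $M$ has topological entropy at least $h_1>h$. By the variational principle, the projection carries an ergodic measure $\nu$ with $h_\nu(g)>h$. Lift it to an ergodic measure $\hat\nu$ on $Y$. The definition of $Y$ gives $\abs{\int\beta\,d\nu}\le4\delta$ and $\int\psi\,d\hat\nu=\lambda$. So $\nu\in\V$, and \eqref{e:spec}, applied to $\hat\mu$ and to $\hat\nu$, proves item (1).

For item (2), choose $\lambda\in\fa$ near $\lambda(\mu)$ with no zero entry, and apply Theorem~\ref{t:katok} to the measure $\nu$ given by (1), taking $\V$ open. In the general case the signs given to the zero entries of $\lambda(\mu)$ are arbitrary. The same is true in the volume case, because the largest exponent of $\mu$ is positive and can absorb the change in the sum. Finally, $g$ is by construction a $C^r$ limit of elements of $\D^\infty$.
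\end{proof}

\section{Proof of Theorem C}

For self-maps we use the persistence of the construction above in place of horseshoes. For $g\in C^1(M,M)$ put
\[\underline h(g)=\sup_{\mathcal U}\ \inf_{G\in\mathcal U}h_{top}(G),\]
where $\mathcal U$ ranges over the $C^1$ neighborhoods of $g$. This function is lower semicontinuous, and $\underline h\le h_{top}$.

\begin{prop}\label{p:maps}
Let $f\in C^\infty(M,M)$ and $3\le r<\infty$. Every $C^r$ neighborhood of $f$ contains a map $g$ with $\underline h(g)=h_{top}(g)$.
\end{prop}

\begin{proof}
We repeat the previous section without the frame extension. That is, we take $X=M$, $\fa=\{0\}$, $\tilde g=g$, and the vector fields of the general case. In \S\ref{s:random}--\S\ref{s:steer} the map $f$ is never inverted, and its derivative is inverted only on the spaces $E_t$. So Proposition~\ref{p:steer} holds, and we let $g=f_\omega$ satisfy it.

We may assume $h_{top}(g)>0$. Let $0<h<h_{top}(g)$, and take an ergodic $\mu$ with $h_\mu(g)>h$. In \S\ref{s:rich}--\S\ref{s:end}, let $y$ range over the natural extension of $(g,\mu)$. The segment of $y$ is now the forward orbit of its projection $x\in M$, with the Oseledets splitting determined by $y$. The estimates \eqref{e:pesin} are available, and Lemma~\ref{l:names} involves only forward orbits. So Lemma~\ref{l:rich} and Proposition~\ref{p:trans} hold with the same proofs. The construction of \S\ref{s:end}, with $\lambda=v=0$, gives a periodic sequence of planes $\Pi^*_i$.

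This construction uses only finitely many scales. At each scale $j$, Lemma~\ref{l:graph} and Proposition~\ref{p:steer} apply to every $G$ with $d_{C^1}(G,g)<a_j^2$. So for all $G$ in a $C^1$ neighborhood of $g$, the same sequence of planes produces $(T_i^*,c)$-separated sets with at least $e^{h_1T_i^*}$ points. Thus $\underline h(g)\ge h_1>h$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\alpha_k$ be finite open covers of $M$ with diameters tending to zero, so that $h(f,\alpha_k)\to h_{top}(f)$ for every $f$. By compactness, the itineraries which give a subcover of $\bigvee_{t<n}f^{-t}\alpha_k$ still give a cover for maps $C^0$-close to $f$. Since $h(f,\alpha_k)$ is an infimum over $n$, it is upper semicontinuous in $f$. Hence
\[\mathcal O_k=\{f:\ h(f,\alpha_k)<\underline h(f)+1/k\}\]
is open in the $C^1$ topology. It contains the maps $g$ of Proposition~\ref{p:maps}, and so also their close smooth approximations. Therefore it is dense in $C^\infty(M,M)$.

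By Baire's theorem, $\underline h=h_{top}$ on a dense subset of $C^\infty(M,M)$. On this subset $\underline h\ge h_H$, by Yomdin's theorem. It follows that $\{\underline h>h_H-\delta\}$ is open and dense in $C^r(M,M)$ for every $r$ and every $\delta>0$.
\end{proof}

\section{Considerations}

{\bf 1.} The index of our horseshoes is determined by the exponents of a measure, as in Theorem B(2). Apart from the symplectic example in Section 3, we do not show that it equals the homological degree in which $h_H(f)$ is attained. For the diffeomorphisms of Theorem B in the general case, horseshoes of index $k$ approach $h_H(g)>0$ as soon as some ergodic measure of entropy at least $h_H(g)$ has $\lambda_k\ge0\ge\lambda_{k+1}$.

\medskip
{\bf 2.} We obtain $h_{top}>h_H-\delta$ on an open and dense set, but $h_{top}\ge h_H$ only on a residual set. Does the exact inequality hold on an open and dense set?

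\medskip
{\bf 3.} The measures in Theorem B are those of the perturbed map, and the perturbation may destroy the entropy of $f$. Can every smooth diffeomorphism of positive entropy be $C^\infty$-approximated by diffeomorphisms with a horseshoe?

\end{document}
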